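\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\J}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Two tangent directions at Fujita's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

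\begin{abstract}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of
dimension $n\geq 2$. We show that for every $m\geq n+2$ the series $|K_X+mL|$
defines an injective morphism whose differential has rank at least two at every
point. The bound on $m$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Our goal is the following statement about adjoint linear series.

\begin{theorem}\label{intro1}
Let $L$ be an ample line bundle on a smooth projective variety $X$ of dimension
$n\geq 2$ over an algebraically closed field of characteristic zero. For every
integer $m\geq n+2$, the series $|K_X+mL|$ is basepoint free and defines an
injective morphism whose differential has rank at least two at every point of
$X$. If $L^n\geq 2$, the same holds for $m=n+1$.
\end{theorem}

Fujita \cite{Fuj87} conjectured that $K_X+mL$ is basepoint free for $m\geq n+1$
and very ample for $m\geq n+2$. Theorem \ref{intro1} covers the whole range of
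the second conjecture, and the hyperplane bundle on $\mathbb{P}^n$ shows that
$n+2$ cannot be lowered. The conjecture asks for rank $n$, and we do not prove
this when $n\geq 3$. On a threefold, at most one tangent direction at each point
is left undecided.

Both conjectures hold for surfaces by Reider's theorem \cite{Rei88}. Freeness was
established in dimension three by Ein and Lazarsfeld \cite{EL93}, in dimension
four by Kawamata \cite{Kaw97} and in dimension five by Ye and Zhu \cite{YZ20}. In
arbitrary dimension, the quadratic bounds of Angehrn and Siu \cite{AS95} and of
Helmke \cite{Hel97} were lowered to $O(n^{4/3})$ by Heier \cite{Hei02}, to
$n(\log\log n+2.34)$ by Ghidelli and Lacini \cite[Theorem 1.1]{GL21}, and to
about $1.78\,n$ by Han \cite{Han26}. A recent preprint of OpenAI \cite{Ope26}
proves freeness for all $m\geq n+1$. It does not treat separation of points, for
which there are bounds in \cite{AS95,GL21,Han26}, nor tangent vectors. The
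general very ampleness theorems of Demailly \cite{Dem93} and Siu \cite{Siu96}
concern $2K_X+mL$, and we know of no bound depending only on $n$ for the very
ampleness of $K_X+mL$ when $n\geq 3$. The main content of Theorem \ref{intro1} is
the assertion on the differential. It has the following consequence.

\begin{corollary}\label{intro2}
In the situation of Theorem \ref{intro1}, every point of $X$ lies on two smooth
members of $|K_X+mL|$ that meet transversally.
\end{corollary}

The proof uses $L$ only through lower bounds on the degrees of subvarieties, so
we obtain a numerical criterion. A line bundle $M$ is said to separate $r$ points
if $H^0(X,M)$ surjects onto $H^0(S,M|_S)$ for every set $S$ of $r$ distinct
points.

\begin{theorem}\label{intro3}
Let $X$ be a smooth complex projective variety of dimension $n$, and let $L$ and
$M$ be line bundles on $X$ with $L$ ample. Let $s_1,\dots,s_n$ be positive real
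numbers such that $L^d\cdot Z\geq s_d$ for every subvariety $Z$ of dimension
$d\geq 1$. For a positive integer $r$ put
\[
\tau_r=\frac{r}{s_1}+\frac{s_1}{s_2}+\dots+\frac{s_{n-1}}{s_n}.
\]
\begin{enumerate}
\item Suppose that $n\geq 2$ and that $M-K_X-\tau_2L$ is ample. Then for every
$x\in X$, the differentials at $x$ of the sections of $M$ that vanish at $x$ span
a space of dimension at least two.
\item Suppose that $M-K_X-\tau_rL$ is ample. Then $M$ separates $r$ points.
\end{enumerate}
\end{theorem}

One can always take $s_d=1$, so that $\tau_r=n+r-1$. Part (2), which comes out of
the same argument as part (1), thus replaces the bound
$r+n-1+\sqrt r\,n(\log\log n+2.34)$ of \cite[Theorem 1.3]{GL21} by $n+r$. The
case $r=1$ of this bound is the theorem of \cite{Ope26}, which we do not assume.
On a surface, the choice $s_1=3$, $s_2=10$ gives $\tau_2<1$, and we recover
Reider's numerical criterion for $K_X+L$ to be very ample.

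Here is an outline of the proof of part (1). Fix a hyperplane
$\Pi\subseteq T_xX$. We must find a section vanishing at $x$ whose differential
is nonzero on $\Pi$. The usual plan is to build a $\mathbb{Q}$-divisor
proportional to $L$ whose multiplier ideal is contained in the ideal of a tangent
vector $\xi\in\Pi$. If the ideal is nontrivial along a positive dimensional set
$Z$, one adds a divisor lifted from $Z$ in order to make $Z$ smaller. This leads
to a chain $Z_1\supsetneq Z_2\supsetneq\cdots$, and there are two difficulties.

The first is the total cost. As in \cite{Ope26}, we work with the sum of the
divisors of a whole basis of sections, and we optimize over the basis. We do this
on every $Z_j$, and all the bases remain free until the end. As in \cite{GL21},
the steps are then estimated together. We start from monomial valuations at two
general points, where counting conditions is easy, and we move the points down
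the chain by the specialization argument of \cite{AS95}. The resulting valuations
detect every step, so that a single inequality bounds the total cost by $\tau_2$.

The second difficulty is that the two points must finally collide in the
direction $\xi$, whereas a tangent vector of a singular variety $Z$ need not be a
limit of secants of $Z$. We therefore let $\xi$ vary in $\Pi$, and at each step
we retain only those directions that are limits of secants. Choose a function $g$
with $\ker dg_x=\Pi$. If $g|_Z$ is not injective near $x$, then some direction
survives. Otherwise $Z$ is a curve that is smooth at $x$, and the last step can
be estimated at $x$ itself. In neither case do we need a bound on the
multiplicity of $Z$.

Several of our tools come from K-stability. Divisors of basis type are due to
Fujita and Odaka \cite{FO18} (see also \cite{BJ20}), and Abban and Zhuang
\cite{AZ22} use bases adapted to two filtrations to carry an estimate down a
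flag. Xu and Zhuang \cite{XZ21} derive convexity statements from the summation
formula for multiplier ideals, and Lemma \ref{addition} is a variant of their
idea. The encoding of several valuative inequalities by one ideal over a flag
variety appears in \cite{Ope26}.

\section{Preliminaries}

\subsection{Notation}

The ground field is $\mathbb{C}$, and varieties are irreducible. In this section
$U=\operatorname{Spec}R$ is a smooth affine variety of dimension $n$. We write
$I_Z$ for the ideal of a closed subscheme $Z\subseteq U$ and $\fm_z$ for the
ideal of a point $z$. Closed subsets carry the reduced structure.

By a \emph{valuation} we mean $v=c\ord_E$, where $E$ is a prime divisor over $U$
and $c$ is a positive rational number. Its log discrepancy is
$A(v)=c\,(1+\ord_EK_{Y/U})$, where $Y$ is a smooth model containing $E$. Its
center is the closure of the image of $E$ in $U$. We say that $v$ \emph{passes
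through} $z$ if the center contains $z$. In that case $v(\fb)$ depends only on
$\fb\OO_{U,z}$. We set $v(0)=\infty$.

A \emph{family of ideals} over $B$ is an ideal sheaf $\fa$ on $U\times B$ such
that all the ideals $\fa_b=\fa\cdot\OO_{U\times\{b\}}$ are nonzero.

\subsection{Multiplier ideals}

For nonzero ideals $\fb_1,\dots,\fb_N$ and $\theta\in\mathbb{R}_{\geq0}^N$, the
multiplier ideal of $\fb^\theta=\prod_l\fb_l^{\theta_l}$ is
\[
\J(\fb^\theta)=\Big\{f\in R \;\Big|\; v(f)+A(v)>\sum_l\theta_l\,v(\fb_l)
\text{ for all valuations } v\Big\}.
\]
It suffices to test finitely many divisors $E$ on a log resolution, and the ideal
depends on $\theta$ only through the integers
$\lfloor\sum_l\theta_l\ord_E\fb_l\rfloor$. We use three known results.

\begin{theorem}[Summation formula]\label{summation}
For nonzero ideals $\fa_1,\dots,\fa_N$ and $c>0$,
\[
\J\big((\fa_1+\dots+\fa_N)^c\big)=\sum_{\lambda_1+\dots+\lambda_N=c}
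\J(\fa_1^{\lambda_1}\cdots\fa_N^{\lambda_N}),
\]
where the $\lambda_l$ are nonnegative real numbers.
\end{theorem}
\begin{proof}
See \cite{Tak06} for $N=2$ and \cite[Corollary 2]{JM08} in general.
\end{proof}

\begin{theorem}[Nadel vanishing]\label{nadel}
Let $L$ and $M$ be line bundles on a smooth projective variety $X$. Let $\fb_l$
be nonzero ideal sheaves such that $\fb_l\otimes L^{e_l}$ is globally generated,
and let $\theta_l\geq0$ be rational. If $M-K_X-(\sum_l\theta_le_l)L$ is ample,
then $H^1(X,M\otimes\J(\fb^\theta))=0$.
\end{theorem}
\begin{proof}
See \cite[Section 9.4]{Laz04}.
\end{proof}

\begin{theorem}[Restriction]\label{restriction}
Let $\fa$ be a family of ideals over a smooth variety $B$ and let $c>0$ be
rational. Then $\J(\fa_b^c)\subseteq\J(\fa^c)\cdot\OO_{U\times\{b\}}$ for every
$b\in B$, with equality for general $b$.
\end{theorem}
\begin{proof}
See \cite[Section 9.5]{Laz04}.
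\end{proof}

\begin{lemma}\label{closed}
Let $\fa$ be a family of ideals over a variety $B$, let $T\subseteq U\times B$ be
a closed subscheme that is finite and flat over $B$, and let $c>0$ be rational.
Then $\Sigma=\{b\in B\mid\J(\fa_b^c)\subseteq I_{T_b}\}$ is closed.
\end{lemma}
\begin{proof}
Replace $B$ by a resolution of a component of $\overline\Sigma$. Then $B$ is
smooth, $\Sigma$ is dense, and we must show that $\Sigma=B$. By the equality in
Theorem \ref{restriction}, the map $\J(\fa^c)\to\OO_T$ vanishes on the fibers
over a dense set of points. Since $\OO_T$ is locally free over $B$, the map is
zero. The inclusion in Theorem \ref{restriction} now gives $\Sigma=B$.
\end{proof}

\subsection{Weights}

\begin{definition}
A \emph{weight} is a finite list $\bt=(\fb_l,t_l)_l$ of nonzero ideals $\fb_l$
and rational numbers $t_l\geq0$. We write $v\geq\bt$ if $v(\fb_l)\geq t_l$ for
all $l$. For a rational number $\alpha>0$ and an ideal $\fc$ we put
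\begin{align*}
\J(\bt,\alpha)&=\{f\in R\mid v(f)+A(v)>\alpha\text{ for all }v\geq\bt\},\\
\bt(\fc)&=\inf\{v(\fc)\mid v\geq\bt\}.
\end{align*}
\end{definition}

If all $t_l$ are zero, then $\J(\bt,\alpha)=0$ and $\bt(\fc)=0$ for $\fc\neq0$.
Otherwise choose a positive integer $q$ such that $q/t_l$ is an integer whenever
$t_l>0$, and let $\fa=\sum_{t_l>0}\fb_l^{q/t_l}$. Then $v\geq\bt$ if and only if
$v(\fa)\geq q$. Hence, by Theorem \ref{summation},
\begin{equation}\label{eqsum}
\J(\bt,\alpha)=\J(\fa^{\alpha/q})=\sum_{\theta\cdot t\geq\alpha}\J(\fb^\theta).
\end{equation}
Computing on a log resolution, we see that $\J(\bt,\alpha)\subseteq\fm_z$ if and
only if some valuation $v\geq\bt$ with $A(v)\leq\alpha$ passes through $z$. We
only evaluate weights for which some $v\geq\bt$ exists. For these and for
$\fc\neq0$, the number $\bt(\fc)$ is rational, since it too is computed on a log
resolution. Multiplying all the $t_l$ and $\alpha$ by the same positive rational
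number does not change $\J(\bt,\alpha)$.

\begin{remark}\label{specialize}
We will apply Lemma \ref{closed} as follows. Let $G$ be a projective variety, and
consider finitely many conditions of the form $\J(\bt,\alpha)\subseteq I_{T_b}$.
Here the ideals of each weight move in families over $B\times G$, each $T$ is as
in the lemma, and the rational numbers in the weights may be chosen in a
prescribed set. By \eqref{eqsum}, the points $b$ for which all the conditions can
be met, for some point of $G$ and some choice of the numbers, form a countable
union of closed subsets of $B$. As $\mathbb{C}$ is uncountable, if this union
contains a dense open subset of a closed set $B'$, then it contains $B'$.
\end{remark}

\begin{lemma}\label{addition}
Let $\mathcal{C}$ be a finite set of nonzero ideals.
\begin{enumerate}
\item Suppose that $\J(\bt,\alpha)$ and $\J(\bt',\alpha')$ are contained in an
ideal $I\neq R$. Then there is a weight $\bt''$ such that
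$\J(\bt'',\alpha+\alpha')\subseteq I$ and $\bt''(\fc)\geq\bt(\fc)+\bt'(\fc)$ for
all $\fc\in\mathcal{C}$.
\item Let $v$ and $v'$ be valuations through a point $z$. Then there is a
valuation $v''$ through $z$ such that $A(v'')\leq A(v)+A(v')$ and
$v''(\fc)\geq v(\fc)+v'(\fc)$ for all $\fc\in\mathcal{C}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(\fb_l)_l$ list the ideals that occur in $\mathcal{C}$, $\bt$ or $\bt'$. Put
$t_l=\bt(\fb_l)$ and $t'_l=\bt'(\fb_l)$. Replacing $\bt$ by $(\fb_l,t_l)_l$ does
not change the set of valuations $v\geq\bt$, and likewise for $\bt'$. Take
$\bt''=(\fb_l,t_l+t'_l)_l$. If $\theta\cdot(t+t')\geq\alpha+\alpha'$, then
$\theta\cdot t\geq\alpha$ or $\theta\cdot t'\geq\alpha'$. Thus (1) follows from
\eqref{eqsum}. For (2), apply (1) to the weights $(\fc,v(\fc))_{\fc}$ and
$(\fc,v'(\fc))_{\fc}$, with $\alpha=A(v)$, $\alpha'=A(v')$ and $I=\fm_z$.
\end{proof}

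\begin{lemma}\label{localize}
Let $T\subseteq U$ be a finite scheme with support $S\neq\emptyset$, and suppose
that $0\neq\J(\bt,\alpha)\subseteq I_T$. Let $Z$ be the union of those components
of the zero set of $\J(\bt,\alpha)$ that meet $S$. Let $\bt'$ be obtained by
appending $(I_Z,\kappa)$ to $\bt$, where $\kappa>0$ is small and rational. Then
$\J(\bt',\alpha)\subseteq I_T\cap I_Z$.
\end{lemma}
\begin{proof}
The ideal $\J(\bt,\alpha)$ is the intersection of the ideals
$\{f\mid v(f)>\alpha-A(v)\}$ for finitely many $v\geq\bt$ with $A(v)\leq\alpha$.
Keep only those $v$ whose centers meet $S$. The union of their centers is $Z$,
and the intersection of their ideals agrees with $\J(\bt,\alpha)$ near $S$. This
intersection is therefore contained in $I_T\cap I_Z$. It suffices to take
$\kappa\leq v(I_Z)$ for all these $v$.
\end{proof}

\section{The inductive construction}\label{sectioninduction}

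From now on $X$, $L$ and $M$ are as in Theorem \ref{intro3}. We treat its two
parts together, by fixing an integer $r$, a finite set $S\subseteq X$ and a set
$\T$ of subschemes of length $r$ with support $S$ in one of the following ways.
\begin{enumerate}
\item[(I)] We have $n\geq2$, $r=2$ and $S=\{x\}$. A hyperplane
$\Pi\subseteq T_xX$ is given, and $\T$ consists of the length two subschemes at
$x$ whose tangent direction lies in $\Pi$.
\item[(II)] The set $S$ has $r$ points and $\T=\{S\}$.
\end{enumerate}
In both cases $I_S^2\subseteq I_T\subseteq I_S$ for all $T\in\T$. We assume that
$M-K_X-\tau_rL$ is ample. Choose rational numbers $a_1,\dots,a_n$ slightly larger
than $r/s_1,s_1/s_2,\dots,s_{n-1}/s_n$, and put $\tau=a_1+\dots+a_n$. Then
\begin{equation}\label{eqdegree}
r\leq a_1\cdots a_d\,(L^d\cdot Z)
\end{equation}
for every subvariety $Z$ of dimension $d\geq1$, and we may fix $\epsilon>0$ such
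that
\begin{equation}\label{eqample}
M-K_X-(1+\epsilon)\tau L\quad\text{is ample.}
\end{equation}
Both conditions are unchanged if we replace $L$ by $qL$ and each $a_i$ by
$a_i/q$. So we may assume that $L$ is very ample. Removing a hyperplane that
misses $S$, we obtain an affine open subset $U=\operatorname{Spec}R$ of $X$,
embedded in an affine space. Degrees of functions refer to this embedding.

\subsection{Blocks}

Let $Z\subseteq U$ be a closed subset of dimension $d\geq1$ containing $S$. It
may be reducible, and it may be $U$. For $0\neq f\in R/I_Z$, let $\deg f$ be the
least degree of a polynomial representing $f$, and let
$\langle f\rangle\subseteq R$ be the preimage of the ideal $(f)$. Define
$\langle F\rangle$ in the same way for a subspace $F\subseteq R/I_Z$. Fix an
integer $e\geq0$ such that $I_Z$ is generated in degrees at most $e$. Then
$\langle f\rangle$ is generated in degrees at most $\deg f+e$.

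Let $V\subseteq R/I_Z$ be the space of functions of degree at most $k$, and let
$h(k)$ be its dimension. We have $h(k)=\nu k^d/d!+O(k^{d-1})$, where $\nu$ is the
sum of the degrees of the $d$-dimensional components of $\overline Z$. For
$\lambda>0$ put
\[
N_d(\lambda)=\#\{\beta\in\mathbb{Z}_{\geq0}^d\mid
a_1\beta_1+\dots+a_d\beta_d<\lambda\}.
\]
We attach two numbers to $V$:
\[
\delta(V)=e\,h(k)+\sum_{i=0}^{k-1}\big(h(k)-h(i)\big),\qquad
\gamma(V)=\sum_{\lambda=1}^{k}\big(h(k)-rN_d(\lambda)\big).
\]
The first is $\sum_l(\deg f_l+e)$ for any basis $(f_l)$ of $V$ adapted to the
filtration by degree. Since
$N_d(\lambda)=\lambda^d/(d!\,a_1\cdots a_d)+O(\lambda^{d-1})$, and
$r\leq a_1\cdots a_d\,\nu$ by \eqref{eqdegree}, we get
\[
\delta(V)=\frac{d\,\nu}{(d+1)!}k^{d+1}+O(k^d),\qquad
\gamma(V)\geq\frac{d\,\nu}{(d+1)!}k^{d+1}-O(k^d).
\]
Hence the following definition is satisfied for all large $k$.

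\begin{definition}
The space $V$ is a \emph{block} on $Z$, of level $k$, if $\dim V>r$ and
$\delta(V)\leq(1+\epsilon)\gamma(V)$.
\end{definition}

For a tuple $\bu=(u_1,\dots,u_r)$ of valuations, write
$\bu(\fc)=\min_iu_i(\fc)$. Let $\phi$ be such a tuple or a weight. Since
$\phi(\fc+\fc')=\min\{\phi(\fc),\phi(\fc')\}$, the sets
\[
V^\lambda=\{f\in V\setminus\{0\}\mid\phi(\langle f\rangle)\geq\lambda\}\cup\{0\}
\]
form a filtration of $V$ by subspaces. We define
\[
\sigma_V(\phi)=\int_0^\infty\dim V^\lambda\,d\lambda
=\max_{(f_l)}\sum_l\phi(\langle f_l\rangle)
=\max_{(F_l)}\sum_l\phi(\langle F_l\rangle).
\]
Here $(f_l)$ runs over the bases of $V$, and $(F_l)$ over the complete flags
$0\neq F_1\subset F_2\subset\dots\subset F_{h(k)}=V$. The first maximum is
attained by every basis adapted to the filtration.

A \emph{system} is a finite formal sum $\sigma=\sum_jc_j\sigma_{V_j}$, where the
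$V_j$ are blocks and the $c_j\geq0$ are rational. We extend $\delta$ and $\gamma$
to systems by linearity, so that
\begin{equation}\label{eqdelta}
\delta(\sigma)\leq(1+\epsilon)\gamma(\sigma).
\end{equation}
Any two filtrations of a finite dimensional vector space have a common adapted
basis. Consequently, given $\sigma$, $\phi$ and $\phi'$, there is a finite set
$\mathcal{C}$ of nonzero ideals such that
\begin{equation}\label{eqsuper}
\phi''\geq\phi+\phi'\text{ on }\mathcal{C}\quad\Longrightarrow\quad
\sigma(\phi'')\geq\sigma(\phi)+\sigma(\phi').
\end{equation}

\begin{definition}
A system $\sigma$ is \emph{bounded} on a subset $\T'\subseteq\T$ if
$\sigma(\bt)\leq\alpha$ whenever $\J(\bt,\alpha)\subseteq I_T$ for some
$T\in\T'$.
\end{definition}

\subsection{Cutting down}

We will add blocks one at a time, each with the largest coefficient that keeps
the system bounded. The next lemma ensures that this threshold is attained.

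\begin{lemma}\label{polytope}
Let $\fb_1,\dots,\fb_N\subseteq I_S$ be nonzero ideals and let $T\in\T$. Put
\[
P=\{\theta\in\mathbb{R}_{\geq0}^N\mid\J(\fb^\theta)\not\subseteq I_T\}
\]
and let $Q$ be the closed convex hull of $P$.
\begin{enumerate}
\item The set $Q$ is a rational polytope. It contains a neighborhood of the
origin in $\mathbb{R}_{\geq0}^N$ and is stable under decreasing coordinates. If
$\theta$ is a vertex of $Q$ and $0<\eta<1$, then $(1-\eta)\theta\in P$.
\item For $\bt=(\fb_l,t_l)_l$, we have $\J(\bt,1)\subseteq I_T$ if and only if
$\theta\cdot t\leq1$ for all $\theta\in Q$.
\item If $(\fb_l)_l$ moves in a family over a base of finite type and $T$ runs
over $\T$, then only finitely many polytopes $Q$ occur.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\J(I_S^{n+1})=I_S^2\subseteq I_T$, the set $P$ lies in the simplex
$\sum_l\theta_l\leq n+1$. The functions
$\lfloor\sum_l\theta_l\ord_E\fb_l\rfloor$ attached to a log resolution cut this
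simplex into finitely many cells whose closures are rational polytopes, and $P$
is a union of cells. Moreover $P$ contains all small $\theta$ and is stable under
decreasing coordinates, and the vertices of $Q$ lie in $\overline P$. This proves
(1).

By \eqref{eqsum}, the inclusion in (2) means that $\theta\cdot t<1$ on $P$. If
$\theta\in P$, then $(1+\eta)\theta\in P$ for small $\eta>0$. So the condition is
equivalent to $\theta\cdot t\leq1$ on $P$, which proves (2).

A log resolution of a family restricts to a log resolution of its general member.
By noetherian induction, finitely many cell decompositions of the simplex serve
for all members. This proves (3).
\end{proof}

\begin{proposition}\label{cut}
Let $\sigma$ be a system that is bounded on a nonempty subset $\T'\subseteq\T$,
and let $V$ be a block on $Z$. Then there are a rational number $c\geq0$, a
scheme $T\in\T'$, a weight $\bw$ and a closed subset $Z'$ such that:
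\begin{enumerate}
\item The system $\sigma'=\sigma+c\sigma_V$ is bounded on $\T'$, and
$\sigma'(\bw)=1$.
\item $\J(\bw,1)\subseteq I_T\cap I_{Z'}$ and $\bw(I_{Z'})>0$.
\item $S\subseteq Z'\subsetneq Z$, and every component of $Z'$ meets $S$.
\end{enumerate}
\end{proposition}
\begin{proof}
A choice of bases of $V$ and of the blocks of $\sigma$ gives a list of ideals
$\fb_l=\langle f_l\rangle$. Let $K$ be the set of nonnegative rational vectors
$t$ such that $\J((\fb_l,t_l)_l,1)\subseteq I_T$ for some choice of bases and
some $T\in\T'$. This inclusion forces $t_l=0$ whenever $\fb_l\not\subseteq I_S$.
Applying Lemma \ref{polytope} to the remaining ideals, we see that $K$ is the set
of rational points of a finite union of rational polytopes.

Let $\ell(t)$ be the sum of the coordinates belonging to the blocks of $\sigma$,
each multiplied by the coefficient of its block. Let $\ell'(t)$ be the sum of the
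coordinates belonging to $V$. If $\J(\bt,1)\subseteq I_T$ with $T\in\T'$, then
$(\bt(\fb_l))_l\in K$ for every choice of bases. It follows that, for $c\geq0$,
the system $\sigma+c\sigma_V$ is bounded on $\T'$ if and only if
$\ell+c\ell'\leq1$ on $K$. This need only be checked at the finitely many
vertices, and it holds for $c=0$.

As $\dim V>r$, some nonzero $f\in V$ vanishes on $S$. The weight $(I_S,1/(n+1))$
then shows that $\ell'$ is not identically zero on $K$. Let $c$ be the minimum of
$(1-\ell)/\ell'$ over the vertices with $\ell'>0$. A vertex attaining the minimum
gives a scheme $T\in\T'$ and a weight $\bt$ with
\[
\J(\bt,1)\subseteq I_T,\qquad\sigma'(\bt)\geq1,\qquad\sigma_V(\bt)>0.
\]
By the last inequality, there is a nonzero $f\in V$ such that every $v\geq\bt$
has its center in the zero set of $\langle f\rangle$. This is a proper closed
subset of $Z$. Lemma \ref{localize} now provides $\bw$ and $Z'$ satisfying (2)
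and (3). Finally $\sigma'(\bw)\geq\sigma'(\bt)\geq1$, and equality holds because
$\sigma'$ is bounded on $\T'$.
\end{proof}

For a closed subset $Z\supseteq S$, let $\T(Z)$ be the set of those $T\in\T$ that
lie in the closure, in the Hilbert scheme of $U$, of the locus of reduced
subschemes of $Z$ of length $r$. This locus is constructible, so its closure is
the same in the Zariski and in the Euclidean topology. We have $\T(U)=\T$, and
$\T(Z')\subseteq\T(Z)$ if $Z'\subseteq Z$. In case (II) we always have
$\T(Z)=\T$. In case (I), $\T(Z)$ is the set of directions in $\Pi$ that belong to
Whitney's cone of limits of secants of $Z$ at $x$ \cite{Whi65}.

\begin{lemma}\label{secant}
In case (I), let $Z$ be a positive dimensional closed subset all of whose
components contain $x$. If $\T(Z)=\emptyset$, then $Z$ is an irreducible curve
that is smooth at $x$.
\end{lemma}
\begin{proof}
Let $g$ be an affine linear function on the ambient space such that $g(x)=0$ and
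the kernel of $dg$ on $T_xX$ is $\Pi$. Suppose that $g|_Z$ is not injective on
any Euclidean neighborhood of $x$. Then there are points $z_i\neq z'_i$ of $Z$,
both tending to $x$, with $g(z_i)=g(z'_i)$. A subsequence of the pairs
$\{z_i,z'_i\}$ converges to a length two scheme at $x$. Its direction is killed
by $dg$, so it belongs to $\T(Z)$, a contradiction.

Thus $g|_Z$ is injective near $x$. It follows that $Z$ has pure dimension one and
that $g\colon(Z,x)\to(\mathbb{C},0)$ is a finite map of germs of degree one. As
$Z$ is reduced, its analytic local ring at $x$ is free of rank one over
$\mathbb{C}\{g\}$. Hence $Z$ is smooth at $x$, and in particular it has only one
component.
\end{proof}

\subsection{The chain}\label{chain}

Start with $Z_0=U$ and $\sigma_0=0$. Suppose that $Z_j$ and $\sigma_j$ have been
defined, that $\dim Z_j>0$ and that $\T(Z_j)\neq\emptyset$. Choose a block $V_j$
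on $Z_j$, of level $k_j$, and apply Proposition \ref{cut} to $\sigma_j$, $V_j$
and $\T(Z_j)$. Call the output
\[
\sigma_{j+1}=\sigma_j+c_j\sigma_{V_j},\qquad T_{j+1},\qquad\bw_{j+1},\qquad
Z_{j+1}.
\]
The system $\sigma_{j+1}$ is bounded on $\T(Z_j)$, hence on $\T(Z_{j+1})$, so the
step can be repeated. Since the $Z_j$ decrease strictly, we reach an index
$s\geq1$ with $\dim Z_s=0$ or $\T(Z_s)=\emptyset$. Put $T=T_s\in\T(Z_{s-1})$.
There are two possibilities.
\begin{enumerate}
\item[(a)] $\dim Z_s=0$, that is, $Z_s=S$. We put $\sigma=\sigma_s$ and
$\bw=\bw_s$.
\item[(b)] $\dim Z_s>0$. Then we are in case (I), and by Lemma \ref{secant} the
set $Z_s$ is an irreducible curve, smooth at $x$. Choose a block $V_s$ on $Z_s$,
of level $k_s$, and apply Proposition \ref{cut} once more, to $\sigma_s$, $V_s$
and the set $\{T\}$. Call the resulting system and weight
$\sigma=\sigma_s+c_s\sigma_{V_s}$ and $\bw$. The resulting closed subset is
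$\{x\}$.
\end{enumerate}
In both cases $\sigma$ is bounded on $\{T\}$, and
\begin{equation}\label{eqend}
\sigma(\bw)=1,\qquad\J(\bw,1)\subseteq I_T,\qquad\bw(I_S)>0.
\end{equation}

\section{The total cost}\label{sectioncost}

We keep the notation of Section \ref{chain}. The aim of this section is the
following estimate.

\begin{theorem}\label{cost}
We have $\gamma(\sigma)\leq\tau$.
\end{theorem}

Choose general linear functions $y_1,\dots,y_n$ on the ambient affine space. For
every component $W$ of every $Z_j$, the map $(y_1,\dots,y_{\dim W})$ is then
generically \'etale on $W$. In case (b), moreover, $y_1-y_1(x)$ is a local
parameter of $Z_s$ at $x$.

\begin{definition}
Let $0\leq j\leq s$ and let $\mu\geq0$ be an integer. A \emph{$(j,\mu)$-test} at
$(z_1,\dots,z_r)\in U^r$ is a tuple $\bu=(u_1,\dots,u_r)$ of valuations such
that:
\begin{enumerate}
\item $u_i$ passes through $z_i$ and $A(u_i)\leq\tau+\mu$ for all $i$.
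\item $u_i(y_p-y_p(z_i))\geq a_p$ for all $i$ and all $1\leq p\leq n$.
\item $\sigma_j(\bu)\geq\gamma(\sigma_j)+\mu$.
\end{enumerate}
\end{definition}

The number $\mu$ will grow along the chain. This is harmless, because it appears
in both (1) and (3) and cancels in the end.

\begin{proposition}\label{test}
For every $0\leq j<s$ there is an integer $\mu\geq0$ such that a $(j+1,\mu)$-test
exists at every point of $(Z_j)^r$.
\end{proposition}
\begin{proof}
We argue by induction on $j$. First let $(z_1,\dots,z_r)$ be a tuple such that
each $z_i$ is a smooth point of $Z_j$, say of local dimension $d_i$, at which the
functions $y_p-y_p(z_i)$ with $p\leq d_i$ are local parameters of $Z_j$. These
tuples form a dense open subset of $(Z_j)^r$.

\emph{Step 1. For some $\mu$ independent of the tuple, there is a $(j,\mu)$-test
$\bu$ with $u_i(I_{Z_j})\geq k_j$ for all $i$.}

If $j=0$, let $u_i$ be the monomial valuation at $z_i$ that gives $y_p-y_p(z_i)$
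the value $a_p$. Then $A(u_i)=\tau$. Since $\sigma_0=0$ and $I_{Z_0}=0$, we may
take $\mu=0$.

Let $j>0$. As $Z_j\subseteq Z_{j-1}$, the induction hypothesis gives a
$(j,\mu')$-test $\bu'$, with $\mu'$ independent of the tuple. Since
$\J(\bw_j,1)\subseteq I_{Z_j}$, there are valuations $v_i\geq\bw_j$ through $z_i$
with $A(v_i)\leq1$. The tuple $\mathbf{v}=(v_i)$ satisfies
$\sigma_j(\mathbf{v})\geq\sigma_j(\bw_j)=1$. Fix a positive integer $N$ with
$N\bw_j(I_{Z_j})\geq k_j$. Let $\mathcal{C}$ consist of the ideal $I_{Z_j}$, the
ideals $(y_p-y_p(z_i))$, and the ideals provided by \eqref{eqsuper} for
$\sigma_j$, $\bu'$ and $N\mathbf{v}$. Applying Lemma \ref{addition}(2) to $u'_i$
and $Nv_i$, we obtain valuations $u_i$ through $z_i$ with
\[
A(u_i)\leq\tau+\mu'+N,\qquad\sigma_j(\bu)\geq\gamma(\sigma_j)+\mu'+N.
\]
They also satisfy $u_i(y_p-y_p(z_i))\geq a_p$ and $u_i(I_{Z_j})\geq k_j$. So we
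may take $\mu=\mu'+N$.

\emph{Step 2. The tuple $\bu$ is a $(j+1,\mu)$-test.}

Let $d=\dim Z_j$ and let $1\leq\lambda\leq k_j$ be an integer. Consider the ideal
of $\OO_{U,z_i}$ generated by $I_{Z_j}$ and the monomials
$\prod_{p\leq d_i}(y_p-y_p(z_i))^{\beta_p}$ with $\sum_pa_p\beta_p\geq\lambda$.
Its colength is $N_{d_i}(\lambda)\leq N_d(\lambda)$, and the value of $u_i$ on it
is at least $\lambda$. Hence the filtration of $V_j$ defined by $\bu$ satisfies
\[
\dim V_j^\lambda\geq\dim V_j-rN_d(\lambda).
\]
Summing over $\lambda$ gives $\sigma_{V_j}(\bu)\geq\gamma(V_j)$. Therefore
$\sigma_{j+1}(\bu)\geq\gamma(\sigma_{j+1})+\mu$.

\emph{Step 3. Specialization.}

Let $G$ be the product of the complete flag varieties of $V_0,\dots,V_j$. A point
of $G$ gives a list of ideals $\langle F_l\rangle$. Let $p_l$ be the coefficient
in $\sigma_{j+1}$ of the block containing $F_l$. A $(j+1,\mu)$-test at a point
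$(z_1,\dots,z_r)\in U^r$ exists if and only if there are a point of $G$ and
rational numbers $t_l\geq0$, with $\sum_lp_lt_l\geq\gamma(\sigma_{j+1})+\mu$,
such that
\[
\J(\bt_i,\tau+\mu)\subseteq\fm_{z_i}\qquad(1\leq i\leq r).
\]
Here the weight $\bt_i$ consists of the pairs $(\langle F_l\rangle,t_l)$ and the
$n$ pairs $((y_p-y_p(z_i)),a_p)$. By Steps 1 and 2 this holds on a dense open
subset of $(Z_j)^r$. By Remark \ref{specialize} it holds on all of $(Z_j)^r$.
\end{proof}

Next we let the points tend to the scheme $T$.

\begin{corollary}\label{limit}
There are an integer $\mu\geq0$ and a weight $\bt$ such that
\[
\J(\bt,\tau+\mu)\subseteq I_T,\qquad\sigma_s(\bt)\geq\gamma(\sigma_s)+\mu.
\]
In case (I) we may also require that $\bt((y))\geq a_1/2$, where $y=y_1-y_1(x)$.
\end{corollary}
\begin{proof}
Since $T\in\T(Z_{s-1})$, there are a smooth pointed curve $(B,0)$ and a finite
flat family of subschemes of $U$ over $B$, whose fiber over $0$ is $T$ and whose
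other fibers are reduced and contained in $Z_{s-1}$. After a finite base change,
the fiber over $b\neq0$ is $\{z_1(b),\dots,z_r(b)\}$ for morphisms
$z_i\colon B\to Z_{s-1}$. Put
\[
g_b=\prod_{i=1}^r\big(y_1-y_1(z_i(b))\big).
\]
For $b\neq0$, Proposition \ref{test} gives an $(s,\mu)$-test $\bu$ at
$(z_i(b))_i$, with $\mu$ independent of $b$. Choose flags computing
$\sigma_s(\bu)$, let $p_l$ be the coefficient of the block containing $F_l$, and
put $t_l=\bu(\langle F_l\rangle)$. Let $\bt$ be the weight consisting of the
pairs $(\langle F_l\rangle,t_l)$ and the pair $((g_b),a_1)$. Then $u_i\geq\bt$
for all $i$, and so
\[
\J(\bt,\tau+\mu)\subseteq\bigcap_i\fm_{z_i(b)},\qquad
\sum_lp_lt_l\geq\gamma(\sigma_s)+\mu.
\]
The intersection is the ideal of the fiber over $b$. By Remark \ref{specialize},
a weight of the same form exists for $b=0$, with
$\J(\bt,\tau+\mu)\subseteq I_T$ and the same inequality. In case (I) we have
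$g_0=y^2$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cost}]
Let $\bt$ and $\mu$ be as in Corollary \ref{limit}. In case (a) we have
$\sigma=\sigma_s$. As $\sigma$ is bounded on $\{T\}$, we get
$\gamma(\sigma)+\mu\leq\sigma(\bt)\leq\tau+\mu$, as required.

Consider case (b), and write $C=Z_s$. We have $\J(\bw_s,1)\subseteq I_T$ for the
same scheme $T$, as well as $\sigma_s(\bw_s)=1$ and $\bw_s(I_C)>0$. Choose a
positive integer $N$ with $N\bw_s(I_C)\geq k_s$. By Lemma \ref{addition}(1),
applied to $\bt$ and $N\bw_s$, and by \eqref{eqsuper}, there is a weight $\bt'$
with
\begin{gather*}
\J(\bt',\tau+\mu+N)\subseteq I_T,\qquad
\sigma_s(\bt')\geq\gamma(\sigma_s)+\mu+N,\\
\bt'(I_C)\geq k_s,\qquad\bt'((y))\geq a_1/2.
\end{gather*}
Every $v\geq\bt'$ is centered at one of the finitely many zeros of $y$ on $C$. By
Lemma \ref{localize} we may assume that every $v\geq\bt'$ is centered at $x$,
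while keeping these four properties.

Let $1\leq\lambda\leq k_s$ be an integer. Since $y$ is a local parameter of $C$
at $x$, the ideal $I_C+(y^{\lceil2\lambda/a_1\rceil})$ of $\OO_{U,x}$ has
colength
\[
\lceil2\lambda/a_1\rceil\leq2\lceil\lambda/a_1\rceil=rN_1(\lambda).
\]
Every $v\geq\bt'$ has value at least $\lambda$ on this ideal. As in Step 2 above,
it follows that $\sigma_{V_s}(\bt')\geq\gamma(V_s)$. Using once more that
$\sigma$ is bounded on $\{T\}$, we conclude that
\[
\gamma(\sigma)+\mu+N\leq\sigma(\bt')\leq\tau+\mu+N.\qedhere
\]
\end{proof}

\section{The main result}

It remains to choose the bases and to apply the vanishing theorem.

\begin{theorem}\label{main}
In either of the cases (I) and (II) of Section \ref{sectioninduction}, there is a
scheme $T\in\T$ such that the image of $H^0(X,M)\to H^0(T,M|_T)$ contains a
nonzero $\OO_T$-submodule.
\end{theorem}
\begin{proof}
Let $\sigma$, $\bw$ and $T$ be as in Section \ref{chain}. In each block of
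$\sigma$, choose a basis adapted both to the filtration defined by $\bw$ and to
the filtration by degree. Let $\fb_l=\langle f_l\rangle$ be the resulting ideals,
let $p_l$ be the coefficient of the block containing $f_l$, and put
$t_l=\bw(\fb_l)$. Put $e_l=\deg f_l+e$, with the integer $e$ of that block, so
that $\fb_l$ is generated in degrees at most $e_l$. By \eqref{eqend},
\eqref{eqdelta} and Theorem \ref{cost},
\[
\sum_lp_lt_l=1,\qquad\sum_lp_le_l\leq(1+\epsilon)\tau.
\]
Both relations remain true when we discard the indices with $t_l=0$. The
remaining $\fb_l$ are contained in $I_S$, because some valuation $v\geq\bw$
passes through each point of $S$. Let $P$ and $Q$ be the sets that Lemma
\ref{polytope} attaches to these ideals and to $T$.

We claim that the vector $p=(p_l)$ lies in $Q$. Otherwise, by Lemma
\ref{polytope}(1), there is a nonnegative rational vector $t'$ with $p\cdot t'>1$
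and $\theta\cdot t'\leq1$ on $Q$. The weight $\bt'=(\fb_l,t'_l)_l$ then satisfies
$\sigma(\bt')>1$, and $\J(\bt',1)\subseteq I_T$ by Lemma \ref{polytope}(2). This
is impossible, as $\sigma$ is bounded on $\{T\}$.

We have $\J((\fb_l,t_l)_l,1)\subseteq\J(\bw,1)\subseteq I_T$, so that
$\theta\cdot t\leq1$ on $Q$. Thus $p$ lies on the face of $Q$ given by
$\theta\cdot t=1$. Some vertex $\theta$ of this face satisfies
\[
\sum_l\theta_le_l\leq\sum_lp_le_l\leq(1+\epsilon)\tau.
\]

Extend $\fb_l$ to an ideal sheaf on $X$ by viewing its generators as sections of
$L^{e_l}$. Then $\fb_l\otimes L^{e_l}$ is globally generated. Let $I_S$ now
denote the ideal sheaf of $S$ on $X$, so that $I_S\otimes L^r$ is globally
generated as well. For a small rational number $\eta>0$, consider the ideal
sheaves
\[
\J'=\J\big(\fb^{(1-\eta)\theta}\big),\qquad
\J''=\J\big(\fb^{(1-\eta)\theta}\,I_S^{\eta/\bw(I_S)}\big).
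\]
Then $\J''\subseteq\J'$, and the two agree outside $S$. By Lemma
\ref{polytope}(1) we have $\J'\not\subseteq I_T$. Every $v\geq\bw$ has value at
least $(1-\eta)+\eta=1$ on the product defining $\J''$. Hence
$\J''|_U\subseteq\J(\bw,1)\subseteq I_T$.

For small $\eta$, Theorem \ref{nadel} and \eqref{eqample} give
$H^1(X,M\otimes\J'')=0$. Therefore $H^0(X,M\otimes\J')$ surjects onto the module
of finite length $M\otimes(\J'/\J'')$. The latter surjects onto the nonzero
submodule $\J'\cdot M|_T$ of $M|_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro3}]
(1) Suppose that the differentials span a space of dimension at most one. Then
they all vanish on some hyperplane $\Pi\subseteq T_xX$. Apply Theorem \ref{main}
in case (I). Every nonzero submodule of $M|_T$ contains $\fm_x\cdot M|_T$. So
some section of $M$ vanishes at $x$ but not on $T$. Its differential is nonzero
on $\Pi$, a contradiction.

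(2) Let $S$ be a set of $r$ points. By Theorem \ref{main} in case (II), some
section of $M$ is nonzero at exactly one point $z$ of $S$. If $r=1$ we are done.
Otherwise, since $\tau_{r-1}<\tau_r$, we know by induction that sections of $M$
take arbitrary values on $S\setminus\{z\}$. Hence they take arbitrary values on
$S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro1}]
The statement is unaffected by extensions of the algebraically closed ground
field, so we may work over $\mathbb{C}$. We apply Theorem \ref{intro3} to
$M=K_X+mL$, with $r=2$ in part (2). The choice $s_1=\dots=s_n=1$ gives
$\tau_2=n+1$. If $L^n\geq2$ we may take $s_n=2$ instead, and then
$\tau_2=n+\frac12$. In both cases $m>\tau_2$. Part (2) shows that $|M|$ is
basepoint free and defines an injective morphism, and part (1) gives the
assertion on the rank.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro2}]
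Fix $x\in X$. By injectivity, $x$ is the only base point of the series of members
of $|K_X+mL|$ through $x$. Bertini's theorem shows that two general members of
this series are smooth and transversal away from $x$. At $x$ their equations have
independent differentials, by Theorem \ref{intro1}.
\end{proof}

\begin{remark}
The assumption that $\Pi$ has codimension one was used only in Lemma
\ref{secant}. To obtain rank three in the same way, one would take $\Pi$ of
codimension two. The lemma is then false: a curve lying on a smooth surface
transversal to $\Pi$ has no limit of secants in $\Pi$, however singular it is. We
do not know how to bound the cost of cutting down such a curve. This is why the
argument does not give the very ampleness conjecture, even for threefolds.
\end{remark}

\end{document}
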